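\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Om}{\Omega}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\tint}{{\textstyle\int}}

\DeclareMathOperator{\Exp}{Exp}
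\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{The Toda conjecture for toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

The equivariant Gromov-Witten invariants of $\CP^1$ are governed by the
equivariant Toda lattice \cite{GetzlerI,GetzlerII,OP}. By the main identity
of \cite{GetzlerII}, the flows of this hierarchy are Lax equations for the
operator
\begin{equation} \label{toda}
K-\nu\log\Lambda , \qquad K=\Lambda+v+q\Lambda^{-1} , \quad
\Lambda=e^{\eps\p_x} ,
\end{equation}
whose symbol is the superpotential of the equivariant mirror of $\CP^1$.

Eguchi, Hori and Xiong \cite{EHX} proposed that the mirror superpotential is
the Lax operator for other targets as well. They treated $\CP^n$ in genus
$0$, with deformations by $H^0$ and $H^2$ only, and expected the higher
genera to come from a quantization. For $n>1$, however, the superpotential is
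a function of $n+1$ variables $x,y_1,\dots,y_n$, which carry a volume form
but no natural symplectic form, and there is no evident operator of which it
is the symbol. As far as we know, the Lax descriptions in the literature (see
for example \cite{MT,Rossi}) all concern theories whose mirror is a curve.

In this paper, we carry out the quantization for every smooth projective
toric variety $X$, equivariantly and in all genera. Instead of deforming the
product, we deform the exponential and the commutator. In any number of
variables, we construct a universal series of differential polynomials
$$
\Exp(W) = e^{W/z} \Bigl( 1 + \frac{\eps^2}{24z^2}\det(\p_i\p_jW) + O(\eps^4)
\Bigr) ,
$$
and a deformation $\{W,\xi\}=\xi(W)+O(\eps^2)$ of the action of
divergence-free vector fields, which preserves the integral of $\Exp(W)$. In
two variables, this integral and this bracket are the trace of the
exponential and the commutator for the Moyal product. In three or more
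variables, we obtain a deformation of Nambu's bracket \cite{Nambu} which is
nonlinear in $W$.

Let $K$ be an $x$-dependent deformation of the Laurent polynomial mirror to
$X$, let $\nu_1,\dots,\nu_n$ be the equivariant parameters, and consider the
period
$$
I(K) = z \int \Exp(K-\nu\cdot y) \, dy_1\dots dy_n .
$$
Normalized like Givental's $I$-function, this is an explicit series with
values in the equivariant cohomology of $X$. Our main result,
Theorem~\ref{main}, describes the integrable hierarchy of $X$ as follows.
\begin{enumerate}
\item Its phase space is the space of $K$ such that $I(K)=z+u+O(z^{-1})$,
modulo the flows of divergence-free vector fields in the $y$-directions. The
Poisson bracket is constant in the coordinate $u$.
\item Its Hamiltonian densities are the coefficients of the negative powers
of $z$ in $I(K)$.
\item Its flows are Lax equations $\p_tK=\{K-\nu\cdot y,\xi\}$.
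\end{enumerate}
Everything is polynomial in $\nu$, except that the Lax equations for the
descendents of the unit require division by one of the $\nu_j$, as they do
for $\CP^1$. All series are formal in $\eps$ and in the Novikov variables. We
take the hierarchy in the form of Buryak's double ramification hierarchy
\cite{Buryak}. By a theorem of Blot, Lewa\'nski and Shadrin \cite{BLS}, it is
Miura equivalent to the Dubrovin-Zhang hierarchy, which has the full
Gromov-Witten partition function of $X$ as a $\tau$-function.

The series $\Exp$ is defined by integrating $\lambda_g$ against one double
ramification cycle for each variable. The integrals with one cycle were
related to the KdV hierarchy in \cite{Buryak}, and those with two cycles to
the Moyal product by Buryak and Rossi \cite{BR2}; the link between
$\lambda_g$ and quantization in two variables goes back to Bousseau
\cite{Bousseau}. The new step is Theorem~\ref{phase}, which says that
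integrating out a variable by stationary phase removes one of the cycles. It
yields an elementary recursion for $\Exp$, and reduces the calculation of the
Hamiltonians to two theorems of Givental.

\section{Notation}

By a \textbf{differential algebra}, we understand a commutative $\Q$-algebra
$\CA$ with $m\ge0$ commuting derivations $\p_j$, complete for a
multiplicative filtration by differential ideals
$\CA=\m_0\supset\m=\m_1\supset\m_2\supset\cdots$. Tensor products with $\CA$,
and rings such as $\CA[y]$ and $\CA(\!(z)\!)$, are always completed for this
filtration. A \textbf{constant} is an element killed by the derivations. We
fix a constant $\hbar\in\m$, which will eventually be $\eps^2$.

If $f$ is a series in $z$, we write $f=f_++f_-$, where $f_-$ is the sum of
the negative powers, and $\res_zf$ for the coefficient of $z^{-1}$. The
derivative of a nonlinear operator $F$ at $W$ in the direction $\xi$ is
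denoted $F'(W)\xi$.

Label the marked points of $\Mbar_{g,r+1}$ by $0,\dots,r$. Given
$a_1,\dots,a_r$, let $a_0=-\sum_{i>0}a_i$ and
$$
\theta(a_1,\dots,a_r) = \half \sum_{i=0}^r a_i^2\psi_i - \half \sum_\delta
a_\delta^2 \, [\delta] .
$$
Here, $\delta$ runs over the boundary divisors with a separating node, and
$a_\delta$ is the sum of the $a_i$ on one side of the node. On curves of
compact type, $\theta$ is the pullback of the theta divisor of the universal
Jacobian, $\theta^g/g!$ is the double ramification cycle, and
$\theta^{g+1}=0$ (Hain \cite{Hain}; see also \cite{GZ,JPPZ}). Since
$\lambda_g$ vanishes on the complement of this locus, we have
\begin{equation} \label{hain}
\lambda_g \, \theta^g/g! = \lambda_g \, \DR_g(a_0,\dots,a_r) , \qquad
\lambda_g \, \theta^{g+1} = 0 .
\end{equation}
The class $\theta$ is additive under gluing at a separating node, so the
first class in \eqref{hain} is multiplicative. Both are compatible with
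forgetting a point with $a_i=0$.

Let $\Om$ be a cohomological field theory, defined over a ring of constants
of $\CA$, with state space $V$, pairing $(-,-)$ and unit $\one$. Raising the
index at the point $0$, we regard its classes as maps
$\Om_{g,r}:V^{\otimes r}\to H^*(\Mbar_{g,r+1})\otimes V$. For
$v_i\in V\otimes\CA$, let
\begin{equation} \label{c}
c_{g,r}(v_1,\dots,v_r) = \hbar^g \lambda_g \prod_{j=1}^m
\frac{\theta_j^g}{g!} \; \Om_{g,r}(v_1,\dots,v_r) ,
\end{equation}
where $\theta_j$ is obtained from $\theta$ by replacing $a_i$ with the action
of $\p_j$ on $v_i$. If $t(z)=\sum_{k\ge0}t_kz^k$ has coefficients in
$V\otimes\CA$, and $t_0,t_1\in V\otimes\m$, define
\begin{equation} \label{J}
\CJ(t) = z\one + t(-z) + \sum_{2g+r\ge2} \frac{1}{r!} \int_{\Mbar_{g,r+1}}
\frac{c_{g,r}(t(\psi_1),\dots,t(\psi_r))}{z-\psi_0} .
\end{equation}
A term containing $\psi_0^k$ and $t_{k_1},\dots,t_{k_r}$ vanishes unless
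$k+\sum_i(k_i-1)\le3g-2$. Thus, the sum converges in
$V\otimes\CA(\!(z)\!)$, and each term of genus $0$ has at least two factors
$t_0$. It follows that
\begin{equation} \label{contract}
t\equiv t' \bmod \m_p \quad\Longrightarrow\quad
\CJ(t)_-\equiv\CJ(t')_- \bmod \m_{p+1} .
\end{equation}

Let $\CL_m(\Om,\hbar)$ be the set of all of the series $\CJ(t)$; we omit
$\Om$ when it is the trivial theory of rank one. The \textbf{tangent vectors}
at $\CJ(t)$ are the series $\CJ'(t)\tau$, where
$\tau\in V\otimes\CA[\![z]\!]$. A point $f$ is determined by $f_+$, and a
tangent vector $T$ at $f$ is determined by $T_+$. The string equation says
that $f/z$ is a tangent vector at $f$. Together with the dilaton equation,
this gives, for a constant $\kappa\in\m$,
\begin{equation} \label{string}
e^{\kappa/z}\CL_m(\Om,\hbar) = \CL_m(\Om,\hbar) , \qquad
e^\kappa\CL_m(\Om,\hbar) = \CL_m(\Om,e^{2\kappa}\hbar) .
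\end{equation}

Two cases of this construction are familiar. The set $\CL_0(\hbar)$ is
completely explicit, by the formula of Faber and Pandharipande \cite{FP}:
\begin{equation} \label{lambdag}
\int_{\Mbar_{g,r+1}} \lambda_g \psi_0^{k_0}\dots\psi_r^{k_r} =
\binom{2g-2+r}{k_0,\dots,k_r} \beta_g , \qquad
\sum_{g=0}^\infty \beta_gx^{2g} = \frac{x/2}{\sin(x/2)} .
\end{equation}
If $m=1$, $\hbar=\eps^2$ and $t=u$ is independent of $z$, the functionals
$$
\tint \res_z z^k(\gamma,\CJ(u)) \, dx , \qquad \gamma\in V , \ k\ge0 ,
$$
are the Hamiltonians of the \textbf{double ramification hierarchy}
\cite{Buryak}, with the densities chosen in \cite{BR1}, up to constants. The
flow of a Hamiltonian $h$ is $\p_tu=\p_x(\delta h/\delta u)$, where the
variational derivative is identified with a vector by means of the pairing.

\section{The action of Givental's group}

In this section, we show how the sets $\CL_m$ for different $m$ are related
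by the heat operator. Formula \eqref{J} defines a set $\CL(c)$, satisfying
\eqref{contract}, for any equivariant family of polydifferential operators
$c_{g,r}$ divisible by $\hbar^g$.

Let $R(z)$ be a power series whose coefficients are differential operators on
$V\otimes\CA$ with constant coefficients, such that $R(0)\equiv1\bmod\m$.
Define $R.c$ by Givental's sum over stable graphs, as in \cite{PPZ}, keeping
only the trees. We root each tree at the leg $0$, place $c$ at the vertices,
$R(\psi_0)$ on the root leg, $R(-\psi_i)^{-1}$ on the other legs, and
$$
\frac{1-R(-\psi')^{-1}R(\psi'')}{\psi'+\psi''}
$$
on the edges, where $\psi'$ belongs to the end nearer the root. Each vertex
may also carry additional points, with input
$\psi\,(1-R(-\psi)^{-1})\one$, which are then forgotten. Our $R(z)$ is the
$R(-z)$ of \cite{PPZ}. The following lemma is well known in genus $0$
\cite{GiventalQ}.

\begin{lemma} \label{covariance}
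$\CL(R.c)=R(z)\CL(c)$.
\end{lemma}
\begin{proof}
Let $f\in\CL(R.c)$. Then $f_-$ is a sum over rooted trees. Let $G(z)$ be the
same sum with the factor $R(\psi_0)$ omitted, so that $f_-=(RG)_-$. Each
input of the root vertex is a leg, an additional point, or an edge leading to
another rooted tree. Hence $G$ is the negative part of the point of $\CL(c)$
whose input $\tilde t$ is the sum of these three contributions:
\begin{align*}
z\one+\tilde t(-z) &= R(z)^{-1}f_+ + \res_\zeta
\frac{1-R(z)^{-1}R(\zeta)}{\zeta-z} \, G(\zeta) \\
&= R(z)^{-1} \bigl( f_+ - (RG)_+ \bigr) .
\end{align*}
(The input at an additional point is divisible by $\psi$, so a rational
component with additional points and at most two other special points
contributes zero. Thus, it does not matter whether stability and the
$\psi$-classes at the vertex are taken before or after forgetting these
points.) Multiplying this point of $\CL(c)$ by $R$, we obtain
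$f_+-(RG)_++RG=f$. This proves that $\CL(R.c)\subset R\CL(c)$.

For the reverse inclusion, it suffices to show that $f\in\CL(c)$ is
determined by $(Rf)_+$. Suppose that $(Rf)_+=(Rf')_+$ and
$f\equiv f'\bmod\m_p$. By \eqref{contract}, $R(f-f')$ is a power series in
$z$ modulo $\m_{p+1}$, so it vanishes modulo $\m_{p+1}$. The result follows
by induction on $p$.
\end{proof}

Now suppose that $\CA$ has $m+n$ derivations, and let $s$ be a constant.
Define $\CJ^s$ and $\CL^s$ by replacing the factors $\theta_j^g/g!$ with
$j>m$ in \eqref{c} by
$$
\sum_{i=0}^g s^{g-i} \, \theta_j^i/i! .
$$
(For one cycle, this deformation is considered in \cite{BR2}.) The series
$\CJ^s(t)$ is polynomial in $s$ in each order, it satisfies the string
equation, and $\CL^0=\CL_{m+n}(\Om,\hbar)$. Let $\Delta=\sum_{j>m}\p_j^2$.

\begin{lemma} \label{heat}
If $s$ is invertible, then $\CL^s=e^{z\Delta/2s}\,\CL_m(\Om,s^n\hbar)$.
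\end{lemma}
\begin{proof}
Let $c$ be the family defining $\CL_m(\Om,s^n\hbar)$. By the second identity
in \eqref{hain}, the family defining $\CL^s$ is
$\exp\bigl(\sum_{j>m}\theta_j/s\bigr)\,c$. The normal bundle of a boundary
divisor has Chern class $-\psi'-\psi''$. Hence, on curves of compact type,
the exponential is a sum over stable trees, as in \cite{JPPZ}, with factors
$$
e^{\psi\Delta/2s} \quad\text{and}\quad
\frac{1-e^{(\psi'+\psi'')\Delta/2s}}{\psi'+\psi''}
$$
on the legs and on the edges. Since $c$ is multiplicative on trees, and
$\Delta\one=0$, the product is $R.c$, where $R(z)=e^{z\Delta/2s}$. Apply
Lemma~\ref{covariance}.
\end{proof}

The first part of the next proposition is a form of the relation of
\cite{BSSZ} on which the recursions of \cite{BR1} are based.

\begin{proposition} \label{tangent}
Let $f\in\CL_m(\Om,\hbar)$, and let $1\le j\le m$.
\begin{enumerate}
\item If $T$ is a tangent vector at $f$, then so is $z\p_jT$.
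\item If $y\in\CA$ satisfies $\p_iy=\delta_{ij}$, then $yf/z$ is a tangent
vector at $f$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may take $j=m$, and adjoin an element $y$ as in (2) if necessary. Deform
the last cycle only, and suppose first that $s$ is invertible. The tangent
spaces of $\CL_{m-1}(\Om,s\hbar)$ are preserved by multiplication by $y$. By
Lemma~\ref{heat}, those of $\CL^s$ are preserved by
$$
e^{z\p_m^2/2s} \, y \, e^{-z\p_m^2/2s} = y + z\p_m/s .
$$
Let $f_s=\CJ^s(t)$ and $T_s=(\CJ^s)'(t)\tau$, where $t$ and $\tau$ do not
depend on $s$. We see that $(sy+z\p_m)T_s$ is tangent at $f_s$. Since
$f_s/z$ and $\p_mf_s$ are tangent at $f_s$, so is
$$
yf_s/z = (y+z\p_m/s)(f_s/z) - \p_mf_s/s .
$$
These two assertions are polynomial identities in $s$, so they hold at $s=0$.
\end{proof}

\section{The exponential and the bracket}

In this section, $\Om$ is the trivial theory, and $t=W$ is a differential
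indeterminate, independent of $z$. Define
$$
\Exp(W) = z^{-1}\CJ(W) .
$$
A count of dimensions shows that the coefficient of $\hbar^gz^{-k}$ in
$\Exp(W)$ is a differential polynomial of degree $k+g(m-2)$ in $W$,
containing $2g$ derivatives in each direction. In particular, $\Exp(W)$ makes
sense as a series in $z^{-1}$ for every $W\in\CA$.

\begin{proposition} \label{P}
We have $\Exp(W)=e^{W/z}P(W)$, where $P=1+\sum_{g>0}\hbar^gP_g$, and $P_g$ is
a polynomial, divisible by $z^{-2}$, in $z^{-1}$ and the derivatives of $W$
of order at least $2$.
\end{proposition}
\begin{proof}
The tangent vector $\CJ/z$ has positive part $1$, so $\p\CJ/\p W=\CJ/z$.
Hence $\CJ=ze^{W/z}P$, where $zP$ is obtained from $\CJ$ by setting the
undifferentiated variable $W$ to zero. The terms of genus $g$ which survive
have $r\le2gm$, so they are finite in number.

If $\p_iy=\delta_{ij}$, the tangent vector $y\CJ/z$ has positive part $y$. It
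therefore equals
$$
\CJ'(W)y = y\,\frac{\p\CJ}{\p W} + \frac{\p\CJ}{\p(\p_jW)} ,
$$
which shows that $\CJ$ does not depend on $\p_jW$.
\end{proof}

The first half of this proof also shows that $\CJ^s(W)=ze^{W/z}P^s(W)$, where
$P^s=1+O(\hbar)$ is in each order a polynomial in $s$, $z^{-1}$ and the
derivatives of $W$.

The coefficient of $z^{-2}$ in $\Exp(W)$ is $\half W^2+O(\hbar)$. Let $M_W$
be its derivative at $W$; this is a differential operator which deforms
multiplication by $W$. Given a vector field $\xi=(\xi^1,\dots,\xi^m)$ with
$\sum_j\p_j\xi^j=0$, define the \textbf{bracket}
$$
\{W,\xi\} = \sum_j \p_j(M_W\xi^j) = \sum_j \xi^j\p_jW + O(\hbar) .
$$
If $\xi$ is dual to $dB_1\wedge\dots\wedge dB_{m-1}$, the leading term is the
Jacobian of $W,B_1,\dots,B_{m-1}$, which is Nambu's bracket.

\begin{proposition} \label{invariance}
If $\xi$ is divergence-free, then
$$
\Exp'(W)\{W,\xi\} = z \sum_j \p_j \bigl( \Exp'(W)\xi^j \bigr) .
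$$
\end{proposition}
\begin{proof}
We have $\CJ'(W)\xi^j=\xi^j+z^{-1}M_W\xi^j+O(z^{-2})$. By
Proposition~\ref{tangent}, the series $z\sum_j\p_j(\CJ'(W)\xi^j)$ is a
tangent vector. Its positive part is $\{W,\xi\}$, so it equals
$\CJ'(W)\{W,\xi\}$. In each order in $\hbar$ and $z^{-1}$, this is an
identity of differential polynomials, so it holds for all $W\in\CA$.
\end{proof}

When $m=2$, let $\pi(B,W)=\p_yB\,\p_xW-\p_xB\,\p_yW$, and let
$B\star W=e^{\eps\pi/2}(B,W)$ be the Moyal product. With $\Lambda=e^y$, this
is the product of difference operators used in \cite{GetzlerII}.

\begin{proposition} \label{moyal}
Let $m=2$, $\hbar=\eps^2$ and $\xi=(\p_yB,-\p_xB)$. Then
$$
\{W,\xi\}=\eps^{-1}(B\star W-W\star B) ,
$$
and $\Exp(W)\equiv\exp_\star(W/z)$ modulo total derivatives.
\end{proposition}
\begin{proof}
The coefficient of $z^{-2}$ in $\Exp(W)$ is quadratic in $W$. By
\cite[Theorem~2.1]{BR2},
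$$
\int_{\Mbar_{g,3}} \lambda_g \, \DR_g(a) \, \DR_g(b) =
\frac{(a_1b_2-a_2b_1)^{2g}}{2^{2g}(2g+1)!} .
$$
Thus $M_W\phi=\frac{\sinh(\eps\pi/2)}{\eps\pi/2}(\phi,W)$, which gives the
first formula.

The integrals of $\Exp(W)$ and $\exp_\star(W/z)$ are now both invariant under
commutators, and they agree at $\eps=0$. Suppose that they differ, and let
$F$ be the variational derivative of the term of lowest order in $\eps$ of
the difference. Invariance gives $\pi(F,W)=0$. But $F$ is nonzero and
homogeneous of positive order in the derivatives. If $F'(W)$ has principal
symbol $\rho(k_x,k_y)$, the derivative of $W\mapsto\pi(F,W)$ has principal
symbol $\rho\cdot(k_y\p_xW-k_x\p_yW)\ne0$, a contradiction.
\end{proof}

\section{Stationary phase}

Let $\CA$ have $m$ derivations, so that $\CA[\![y_1,\dots,y_n]\!]$ has $m+n$.
Let
$$
W_0 = \half A(y,y) + W_{\ge3}(y)
$$
be a power series whose coefficients are constants of $\CA$, where the matrix
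$A$ is invertible and $W_{\ge3}$ vanishes to third order. The stationary
phase expansion of $\int e^{W_0/z}\phi\,dy$, divided by the Gaussian
integral, is
$$
\langle\phi\rangle = \exp\bigl( -\half z A^{-1}(\p_y,\p_y) \bigr) \bigl(
e^{W_{\ge3}/z} \phi \bigr) \Big|_{y=0} .
$$
Giving $y$ weight $1$ and $z$ weight $2$, we see that each coefficient is a
finite sum. If $\phi$ is independent of $z$, then
$\langle\phi\rangle=\phi(0)+O(z)$. Integration by parts takes the form
$\langle(z\p_{y_j}+\p_{y_j}W_0)\phi\rangle=0$.

\begin{theorem} \label{phase}
Let $P$ be the series of Proposition~\ref{P} in $m+n$ variables. If
$w\in\m[\![y]\!]$, then
$$
z \bigl\langle e^{w/z}P(W_0+w) \bigr\rangle \in \CL_m(\hbar\det A) .
$$
\end{theorem}
\begin{proof}
Let $\langle-\rangle_s$ be defined with $s+A$ in place of $A$, and let
$$
F_s = z \bigl\langle e^{w/z}P^s(W_0+w) \bigr\rangle_s .
$$
Since $F_s\equiv z+O(z^2)\bmod\m$, we have $(F_s)_+=z+t(-z)$ with
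$t_0,t_1\in\m$. We will prove that
\begin{equation} \label{Fs}
F_s \in \CL_m(\hbar\det(s+A)) ,
\end{equation}
that is, that $F_s$ equals the corresponding series $\CJ(t)$.

Modulo $\m_p$, each coefficient of this equation involves only finitely many
Taylor coefficients of $W_0$ and $w$. We may therefore suppose that $W_0$ and
$w$ are polynomials in $y$, with indeterminate coefficients $a_\alpha$ and
$w_\alpha$. Both sides of the equation are then defined over the algebra
$$
\CB = \Q[s,a_\alpha,\det(s+A)^{-1}][\![\hbar,\p^\beta w_\alpha]\!] ,
$$
and the theorem is its specialization at $s=0$. Since $\CB$ embeds in
$$
\CB' = \Q[s,s^{-1}][\![a_\alpha,\hbar,\p^\beta w_\alpha]\!] ,
$$
it is enough to prove \eqref{Fs} over $\CB'$.

Over $\CB'[y]$, the function $W=W_0+w$ lies in the ideal $\m$, and $s$ is
invertible. Lemma~\ref{heat} applies to $\CJ^s(W)$, and on setting $y=0$, we
obtain
\begin{equation} \label{pointwise}
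e^{-z\Delta/2s} \bigl( ze^{W/z}P^s(W) \bigr) \Big|_{y=0} \in \CL_m(s^n\hbar) .
\end{equation}
The functional $\phi\mapsto e^{-z\Delta/2s}\phi|_{y=0}$ is the Gaussian
average with weight $e^{s|y|^2/2z}$. Hence
$$
e^{-z\Delta/2s} \bigl( e^{A(y,y)/2z}\phi \bigr) \Big|_{y=0} =
\det(1+A/s)^{-1/2} \exp\bigl( -\half z(s+A)^{-1}(\p_y,\p_y) \bigr) \phi
\Big|_{y=0} .
$$
It follows that the series in \eqref{pointwise} equals
$\det(1+A/s)^{-1/2}F_s$. The second formula of \eqref{string} now gives
\eqref{Fs}.
\end{proof}

The case $m=0$ of this theorem allows us to calculate $P$, and hence the
bracket, from \eqref{lambdag} alone.

\begin{corollary} \label{recursion}
The series $P$ is the only one of the form described in Proposition~\ref{P}
such that $z\langle P(W_0)\rangle\in\CL_0(\hbar\det A)$ for all $W_0$. It is
invariant under linear changes of variables of determinant $\pm1$, and
$$
P_1 = \frac{\det(\p_i\p_jW)}{24z^2} .
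$$
\end{corollary}
\begin{proof}
By \eqref{contract}, the condition expresses $(z\langle P_g\rangle)_-$ in
terms of $P_1,\dots,P_{g-1}$. Since $\langle\phi\rangle=\phi(0)+O(z)$, this
determines the coefficients of $zP_g$ one at a time, starting with the
highest pole. Invariance follows from uniqueness. Finally, the input $t$ of
$z\langle P\rangle$ has $t_0,t_1=O(\hbar)$, so the only term of order $\hbar$
in its negative part is the one with $g=1$ and $r=0$, namely
$\hbar\det A/24z$.
\end{proof}

For example, in one variable, the recursion gives
\begin{equation} \label{kdv}
P = 1 + \frac{\hbar\,\p^2W}{24z^2} + \hbar^2 \Bigl( \frac{\p^4W}{1152z^3} +
\frac{7(\p^2W)^2}{5760z^4} \Bigr) + O(\hbar^3) .
\end{equation}
In any number of variables, if $C^{ij}$ is the matrix of cofactors of the
Hessian of $W$, then
$$
\{W,\xi\} = \sum_l \xi^l\p_lW + \frac{\hbar}{24} \sum_{i,j,l} (\p_lC^{ij}) \,
\p_i\p_j\xi^l + O(\hbar^2) .
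$$

\section{Lax functions and their periods}

Let $X$ be a smooth projective toric variety of dimension $n$, whose fan has
rays $b_1,\dots,b_N\in\Z^n$. Its equivariant cohomology $H$ is generated by
the toric divisors $D_i$, and has a basis over $\Q$ consisting of the
monomials $D^l$ such that the support of $l\in\N^N$ spans a cone. The
equivariant parameters are $\nu_j=\sum_ib_{ij}D_i$. We identify $H_2(X,\Z)$
with the kernel of $b:\Z^N\to\Z^n$, and denote by $\NE$ the monoid of lattice
points in the Mori cone.

Our description of the mirror follows Iritani \cite{Iritani}. For
$\mu\in\Z^n$, let $\Psi(\mu)\in\N^N$ be the unique vector supported on a cone
with $b(\Psi(\mu))=\mu$. If $l\in\N^N$, then $l-\Psi(b(l))\in\NE$, by the
convexity of the support functions of nef divisors. Write $\Lambda^l$ for the
monomials in the algebra of the monoid $\N^N+\NE$, and $Q^d=\Lambda^d$ for
$d\in\NE$. This algebra is free over $\Q[\NE]$, with basis
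$e_\mu=\Lambda^{\Psi(\mu)}$. From now on, $\p_1,\dots,\p_n$ denote the
derivations
$$
\p_j\Lambda^l = b(l)_j \, \Lambda^l .
$$

Let $\CA$ be a differential algebra over $\Q[\NE]$, with $m$ derivations,
such that $Q^d$ is a constant in $\m$ for $d\ne0$. The completion $\CO$ of
$\bigoplus_\mu\CA[\nu]e_\mu$ is a differential algebra with $m+n$
derivations. A \textbf{Lax function} is an element $K\in\CO$ which is
congruent modulo $\m$ to
$$
K_0 = \Lambda_1+\dots+\Lambda_N .
$$
By Proposition~\ref{P}, $\Exp(K)$ lies in $e^{K_0/z}\CO[z,z^{-1}]$. Define an
$\CA[\nu,z,z^{-1}]$-linear map from this module to
$H\otimes\CA(\!(z^{-1})\!)$ by
\begin{equation} \label{oint}
\oint e^{K_0/z}\Lambda^l = \sum_{d\in H_2(X,\Z)} Q^d \prod_{i=1}^N
\frac{\prod_{c\le0}(D_i+cz)}{\prod_{c\le d_i-l_i}(D_i+cz)} .
\end{equation}
A term vanishes unless $\{i\mid d_i<l_i\}$ spans a cone. In this case,
$l+l'=d+\Psi(\mu)$ for some $l'\in\N^N$ and $\mu$, so that $d\in\NE$. The
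\textbf{period} of a Lax function is
$$
I(K) = z \oint \Exp(K) .
$$

Let $\sigma$ be a maximal cone, and let $\chi_i=D_i|_\sigma$, $i\in\sigma$,
be the weights at the corresponding fixed point. Every nef class is a
nonnegative combination of the $D_i$ with $i\notin\sigma$. Hence, each
$\Lambda_i$ with $i\notin\sigma$ is a Laurent monomial in
$\{\Lambda_j\mid j\in\sigma\}$ times $Q^d$, where $0\ne d\in\NE$. After
extending scalars to $\Q(\nu)$, the substitution
$\Lambda_i=\chi_ie^{b_i\cdot y}$, $i\in\sigma$, thus maps $\CO$ to the power
series in $y$, compatibly with the derivations. Let
$\langle-\rangle_\sigma$ be the stationary phase expansion for
$$
W_\sigma = \sum_{i\in\sigma} \chi_i \bigl( e^{b_i\cdot y}-1-b_i\cdot y \bigr) .
$$
The Hessian of $W_\sigma$ has determinant
$\chi_\sigma=\prod_{i\in\sigma}\chi_i$. By Stirling's formula,
$\langle1\rangle_\sigma=\Gamma_\sigma^{-1}$, where
$$
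\Gamma_\sigma = \exp\biggl( \sum_{i\in\sigma} \sum_{k=1}^\infty
\frac{B_{2k}}{2k(2k-1)} \Bigl(\frac{z}{\chi_i}\Bigr)^{2k-1} \biggr) .
$$

\begin{lemma} \label{periods}
Let $\Phi=e^{K_0/z}\phi$, where $\phi\in\CO[z,z^{-1}]$.
\begin{enumerate}
\item We have $\oint(z\p_j-\nu_j)\Phi=0$.
\item The component of $\oint\Phi$ in $H^0$ is the coefficient of $e_0$ in
$\Phi$, evaluated at $\nu=0$.
\item Modulo $\m$, we have
$\oint e^{K_0/z}e_\mu\equiv\prod_i\prod_{0\le c<\Psi(\mu)_i}(D_i-cz)$.
\item The restriction of $\oint\Phi$ to the fixed point $\sigma$ is in each
order a rational function of $z$, whose expansion at $z=0$ is
$\Gamma_\sigma\langle e^{\sum_{i\notin\sigma}\Lambda_i/z}\phi\rangle_\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $\Lambda^l$ by $\Lambda_i\Lambda^l$ multiplies the term $d$ of
\eqref{oint} by $D_i+(d_i-l_i)z$. Multiplying by $b_{ij}$ and summing over
$i$, we obtain (1). Parts (2) and (3) follow on setting $D_i=0$ and $Q=0$
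respectively.

If $a\in\Z^\sigma$, integration by parts shows that
$\langle(\Lambda_i-\chi_i+a_iz)\Lambda^a\rangle_\sigma=0$, and hence that
$$
\Gamma_\sigma\langle\Lambda^a\rangle_\sigma = \prod_{i\in\sigma}
\frac{\prod_{c\le0}(\chi_i+cz)}{\prod_{c\le-a_i}(\chi_i+cz)} .
$$
Given $r_i\ge0$ for $i\notin\sigma$, we have
$\Lambda^l\prod_{i\notin\sigma}\Lambda_i^{r_i}=Q^d\Lambda^a$, where
$d_i=l_i+r_i$ for $i\notin\sigma$ and $a_i=l_i-d_i$ for $i\in\sigma$. Since
$D_i|_\sigma=0$ for $i\notin\sigma$, the factor $i$ of \eqref{oint} restricts
to $1/(r_i!\,z^{r_i})$, and it restricts to zero if $d_i<l_i$. This proves
(4), term by term.
\end{proof}

Let $\Om$ be the equivariant Gromov-Witten theory of $X$, with state space
$H$, and define $S(z)$ by
$$
(S(z)\gamma,\gamma') = (\gamma,\gamma') + \sum_{d\ne0} Q^d \Bigl\langle
\gamma , \frac{\gamma'}{z-\psi} \Bigr\rangle_{0,2,d} .
$$
Its coefficients are rational in $z$, and we have $S(-z)^*S(z)=1$ and
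$S(z)\one=\one+O(z^{-2})$. We need two theorems of Givental.

The first is the \textbf{mirror theorem} (\cite{GiventalT}; see \cite{CCIT}
for the general case). It says that
$$
I_\tau = z \sum_d Q^d \prod_{i=1}^N e^{\tau_i(d_i+D_i/z)}
\frac{\prod_{c\le0}(D_i+cz)}{\prod_{c\le d_i}(D_i+cz)}
$$
lies on the genus $0$ descendent cone of $X$. This cone is the image under
$S$ of the ancestor cone \cite[Appendix~2]{CG}, so $S^{-1}I_\tau$ is a
Laurent polynomial in $z$ in each order in $Q$ and $\tau$. For $l\in\N^N$,
the series \eqref{oint} is obtained by applying
$z^{-1}\prod_i\prod_{0\le c<l_i}(z\p_{\tau_i}-cz)$ to $I_\tau$ at $\tau=0$.
Hence
\begin{equation} \label{mirror}
S^{-1}\oint\Phi \in H\otimes\CA[z,z^{-1}] .
\end{equation}

The second is the \textbf{localization theorem}. Let $\omega$ be the
topological field theory on $H\otimes_{\Q[\nu]}\Q(\nu)$ defined by the cup
product, and let $\Gamma$ be the diagonal matrix with entries
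$\Gamma_\sigma$. There are a symplectic power series $R(z)$ and a diagonal
matrix $U$ over $\Q(\nu)[\![Q]\!]$, with $R(0)\equiv1$ and $U\equiv0$ modulo
$Q$, such that
\begin{equation} \label{localization}
\Om = R.\omega , \qquad S(z)R(z) = \Gamma \, e^{U/z} .
\end{equation}
Here, $R.\omega$ is the sum over all stable graphs, and $S$ is expanded at
$z=0$. (Our $R(-z)$ is Givental's $\Psi R(z)$.) See
\cite[Theorem~9.1]{GiventalQ} and \cite{CGT} for the potentials, and
\cite{Janda,Teleman} for the statement at the level of classes.

\begin{theorem} \label{period}
If $K$ is a Lax function, then $S^{-1}I(K)\in\CL_m(\Om,\hbar)$.
\end{theorem}
\begin{proof}
By \eqref{mirror}, $f=S^{-1}I(K)$ is a Laurent polynomial in $z$ in each
order. We may therefore calculate it over $\Q(\nu)$, by expanding both
factors at $z=0$. By \eqref{localization},
$$
f = R \, e^{-U/z} \, \Gamma^{-1}I(K) .
$$
Fix $\sigma$, and let $w=K-\sum_{i\in\sigma}\Lambda_i\in\m[\![y]\!]$. The
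functions $K$ and $W_\sigma+w$ differ by an affine function of $y$, so
$P(K)=P(W_\sigma+w)$. By Lemma~\ref{periods}(4) and Theorem~\ref{phase},
$$
\Gamma_\sigma^{-1}I(K)|_\sigma = z \bigl\langle e^{w/z}P(W_\sigma+w)
\bigr\rangle_\sigma \in \CL_m(\hbar\chi_\sigma) .
$$
On the summand $\sigma$, the map $\omega_{g,r}$ is multiplication by
$\chi_\sigma^g$. Thus
$\prod_\sigma\CL_m(\hbar\chi_\sigma)=\CL_m(\omega,\hbar)$, and this set is
preserved by $e^{-U/z}$, by \eqref{string}.

It remains to observe that $R\,\CL_m(\omega,\hbar)=\CL_m(\Om,\hbar)$. Indeed,
the class $\lambda_g\prod_j\theta_j^g/g!$ kills the graphs in $R.\omega$
which are not trees, is multiplicative on trees, and is compatible with
forgetting the additional points, whose inputs are constant. Hence
Lemma~\ref{covariance} applies. Since $f$ and $\Om$ are defined over
$\Q[\nu]$, so is the resulting identity $f=\CJ(t)$.
\end{proof}

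For $m=0$, this is a mirror theorem in all genera for the invariants of $X$
with an insertion of $\lambda_g$. For example, take $K=K_0$ and $\nu=0$. If
$X=\CP^1$, it follows from \eqref{kdv} that the coefficient of $\hbar^2Q^0$
in $I(K_0)$ is $-(D_1+D_2)/2880z^2$, in agreement with the value
$\int_{\Mbar_{2,1}}\lambda_1\lambda_2\psi=1/2880$. If $X=\CP^2$, the Hessian
of $K_0$ has determinant
$\Lambda_1\Lambda_2+\Lambda_1\Lambda_3+\Lambda_2\Lambda_3$, and
Lemma~\ref{periods}(2) gives
$$
\langle \lambda_1\tau_{3d-2}(\mathrm{pt}) \rangle_{1,d} =
\frac{d^2}{8\,d!^3} ,
$$
as one also finds by writing $\lambda_1$ as a boundary class.

\section{Hamiltonians and Lax equations}

In this section, we take $m=1$ and $\hbar=\eps^2$, and write $\p_0=\p_x$. Let
$u=\sum_\alpha u^\alpha\gamma_\alpha$, where $\{\gamma_\alpha\}$ is a basis
of $H$ over $\Q[\nu]$. Let $\CA$ be the algebra of differential polynomials
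in the $u^\alpha$ over $\Q[\NE][\eps]$, completed so that $\CA/\m=\Q$.

If $\xi=(\xi^0,\dots,\xi^n)\in\CO^{n+1}$ is divergence-free, let
$$
\{K,\xi\}_\nu = \{K,\xi\} - \sum_{j=1}^n \nu_j\xi^j .
$$
By Proposition~\ref{P}, this is the bracket $\{K-\nu\cdot y,\xi\}$.
Proposition~\ref{invariance} and Lemma~\ref{periods}(1) show that
\begin{equation} \label{conservation}
I'(K)\{K,\xi\}_\nu = z\,\p_x \bigl( I'(K)\xi^0 \bigr) .
\end{equation}
Let $\CV$ be the space of divergence-free vector fields with $\xi^0=0$. If
$\xi\in\CV$ vanishes modulo $\m$, its flow may be integrated order by order,
and by \eqref{conservation}, it preserves $I(K)$. A \textbf{gauge
transformation} is a convergent composition of such flows.

Let $\CH=\Q\oplus H^{>0}[z]\subset H[z]$, and let $\CO^+\subset\CO$ consist
of the elements in which the coefficient of $e_0$ vanishes. Since
$z\Exp(K)=z+K+O(z^{-1})$, Lemma~\ref{periods}(2) shows that
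$$
I(K)_+ - z \in \CH\otimes\m ,
$$
and that $(I'(K)\phi)_+$ lies in $\CH\otimes\CA$ for $\phi\in\CO$, and in
$H^{>0}[z]\otimes\CA$ for $\phi\in\CO^+$.

\begin{lemma} \label{exact}
If $K$ is a Lax function, the sequence
$$
\CV \xrightarrow{\ \{K,-\}_\nu\ } \CO \xrightarrow{\ (I'(K)-)_+\ }
\CH\otimes\CA \longrightarrow 0
$$
is exact, and the second map takes $\CO^+$ onto $H^{>0}[z]\otimes\CA$.
\end{lemma}
\begin{proof}
By \eqref{conservation}, the sequence is a complex. Its associated graded
complex is the tensor product of its reduction modulo $\m$ with
$\operatorname{gr}\CA$. By completeness, we may therefore suppose that
$\CA=\Q$, so that $Q=\eps=0$ and $K=K_0$. Then $\CO^+$ is an ideal containing
the elements $\p_jK_0$, and the second map is
$\Pi(\phi)=\oint e^{K_0/z}\phi$. Extended to $\CO[z]$, it kills the images of
the commuting operators
$$
\nabla_j = z\p_j + \p_jK_0 - \nu_j , \qquad 1\le j\le n .
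$$

By Lemma~\ref{periods}(3), $\Pi$ maps $E=\bigoplus_{\mu\ne0}\Q[z]e_\mu$
isomorphically onto $H^{>0}[z]$. Modulo $\sum_j\nabla_j\CO^+[z]$, we may
lower the degree in $\nu$ of any element of $\CO^+[z]$ until it lies in $E$.
Hence
\begin{equation} \label{kernel}
\ker\Pi\cap\CO^+[z] = \sum_j \nabla_j\CO^+[z] .
\end{equation}
We may instead lower its degree in $z$, since
$z\mu_je_\mu\equiv(\nu_j-\p_jK_0)e_\mu$. Hence $\Pi(\CO^+)=H^{>0}[z]$. As
$\Pi(e_0)=1$, this proves both assertions of surjectivity.

Now let $\phi\in\CO$ satisfy $\Pi(\phi)=0$. The coefficient of $e_0$ in
$\phi$ vanishes at $\nu=0$, so it has the form $-\sum_j\nu_j\kappa^j$, with
$\kappa^j\in\Q[\nu]$. Subtracting $\{K_0,\kappa\}_\nu$, we may suppose that
$\phi\in\CO^+$. By \eqref{kernel}, $\phi=\sum_j\nabla_j\eta^j$, where
$\eta^j\in\CO^+[z]$. Let $z^p\eta_p$ be the leading term of $\eta$. Since
$\phi$ is independent of $z$, the vector field $\eta_p$ is divergence-free.
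As it has no constant term, we have $\eta_p^j=\sum_i\p_i\beta^{ij}$, where
$\beta^{ij}=-\beta^{ji}\in\CO^+$. If $p>0$, we may replace $\eta^j$ by
$\eta^j-z^{p-1}\sum_i\nabla_i\beta^{ij}$, which lowers $p$ without changing
$\phi$. When $p=0$, we have $\eta\in\CV$ and $\phi=\{K_0,\eta\}_\nu$.
\end{proof}

\begin{theorem} \label{main}
Let $X$ be a smooth projective toric variety.
\begin{enumerate}
\item There is a Lax function $K$, unique up to gauge transformation, such
that
$$
I(K)=z+u+O(z^{-1}) .
$$
\item We have $I(K)=S(z)\CJ(u)$. Thus, the functionals
$$
h_{\gamma,k} = \tint \res_z z^k(\gamma,I(K)) \, dx , \qquad \gamma\in H , \
k\ge0 ,
$$
are the Hamiltonians of the equivariant double ramification hierarchy of $X$,
up to Casimirs and the constant triangular change of basis given by $S$.
\item Let $\gamma\in H^{>0}$, and let $\p_{\gamma,k}$ be the flow of
$h_{\gamma,k}$. There is a divergence-free vector field $\xi\in\CO^{n+1}$,
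with $(I'(K)\xi^0)_+=(-z)^k\gamma$, such that
$$
\p_{\gamma,k}K = \{K,\xi\}_\nu .
$$
\end{enumerate}
\end{theorem}
\begin{proof}
If $\phi\in\CO$ vanishes modulo $\m_p$, where $p>0$, then
$I(K+\phi)\equiv I(K)+I'(K)\phi$ modulo $\m_{p+1}$. Starting from $K_0$, we
may thus solve the equation $I(K)_+=z+u$ order by order, by the surjectivity
in Lemma~\ref{exact}. Suppose that two solutions agree modulo $\m_p$. By the
exactness of the associated graded complex, their difference is congruent
modulo $\m_{p+1}$ to $\{K,\eta\}_\nu$, where $\eta\in\CV$ vanishes modulo
$\m_p$. It is removed by the flow of $\eta$. This proves (1).

Since $S=1+O(z^{-1})$ and $S\one=\one+O(z^{-2})$, the positive part of
$S^{-1}I(K)$ is $z+u$. Part (2) now follows from Theorem~\ref{period}.

For (3), let $\tau(z)=(S(z)^*z^k\gamma)_+$. By (2), $h_{\gamma,k}$ differs by
a Casimir from $\tint\res_z(\tau(z),\CJ(u))\,dx$. Consider the tangent vector
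$T=\CJ'(u)\tau$. The classes in \eqref{J} are symmetric in all of the marked
points, and $\tau$ is constant; exchanging the root with the point which
carries $\tau$, we see that, up to a constant vector,
$$
\res_z T = \delta h_{\gamma,k}/\delta u .
$$
By Proposition~\ref{tangent}, $z\p_xT$ is a tangent vector. Its positive part
is $\p_{\gamma,k}u$, so
\begin{equation} \label{flow}
\p_{\gamma,k}\CJ(u) = z\p_xT .
\end{equation}

Since $T_+=\tau(-z)=(S^{-1}(-z)^k\gamma)_+$, we have
$(ST)_+=(-z)^k\gamma$. By Lemma~\ref{exact}, there is an element
$\xi^0=\sum_{\mu\ne0}\xi_\mu e_\mu$ of $\CO^+$ with
$(I'(K)\xi^0)_+=(-z)^k\gamma$. Theorem~\ref{period}, applied over the dual
numbers, shows that $S^{-1}I'(K)\xi^0$ is a tangent vector at $\CJ(u)$. It
has the same positive part as $T$, and hence $I'(K)\xi^0=ST$. Complete
$\xi^0$ to a divergence-free vector field by setting
$$
\xi^j = - \sum_{\mu\ne0} \frac{\mu_j}{|\mu|^2} \, (\p_x\xi_\mu) \, e_\mu ,
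\qquad 1\le j\le n .
$$
By \eqref{conservation} and \eqref{flow},
$$
I'(K) \bigl( \p_{\gamma,k}K - \{K,\xi\}_\nu \bigr) = S \bigl(
\p_{\gamma,k}\CJ(u) - z\p_xT \bigr) = 0 .
$$
By Lemma~\ref{exact}, the Lax equation holds after adding an element of $\CV$
to $\xi$.
\end{proof}

All of the formulas in this theorem may be specialized to $\nu=0$. The class
$\nu_j\one$ lies in $H^{>0}$, so $\nu_j\p_{\one,k}$ is also given by a Lax
equation. Thus, every flow has Lax form once one equivariant parameter is
inverted, and the non-equivariant descendents of the unit are limits of Lax
flows. This is the way in which the logarithmic flows of the Toda chain
\cite{CDZ} are obtained in \cite{GetzlerII}.

For $n>1$, the Lax function of Theorem~\ref{main} is found by inverting a
mirror map, and we do not assert that it has finitely many monomials. For
$n=1$, it may be taken to be the function in \eqref{toda}. Indeed, let
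$$
K = \Lambda_1 + v + e^\varphi\Lambda_2 = \Lambda+v+q\Lambda^{-1} , \qquad
q=Qe^\varphi .
$$
Give $z$, $v$, $\Lambda_i$ and $D_i$ degree $1$, and $\varphi$ and $\eps$
degree $0$. In two variables, $\Exp(K)$ has degree $0$, so $I(K)$ has degree
$1$. Since $I(K)_+-z\in\CH\otimes\m$, it follows that $I(K)_+=z+u$, where
$$
u = v + \varphi D_2 + O(\eps^2)
$$
is a Miura transformation. By Proposition~\ref{moyal}, the equations of
Theorem~\ref{main}(3) become
$$
\eps\,\p_{\gamma,k}K = [B,K-\nu\log\Lambda] ,
$$
where $B$ is a difference operator with $\xi=(\p_yB,-\p_xB)$. Finally, at
$\nu=0$, Lemma~\ref{periods}(2) and Proposition~\ref{moyal} show that the
descendents of the point class have Hamiltonians
$$
h_{\mathrm{pt},k} = \tfrac{1}{(k+2)!} \Res(K^{k+2}) ,
$$
where $\Res$ is the trace on difference operators. These are the Hamiltonians
of the Toda chain, with the normalization found in \cite{GetzlerII}.

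\end{document}
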